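\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{corB}{Corollary 2}
\newtheorem*{thmC}{Theorem 3}
\newtheorem*{corD}{Corollary 4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\F{\mathbb{F}}
\def\G{\Gamma}\def\M{\mathcal{M}}\def\E{\mathcal{E}}\def\H{\mathcal{H}}
\def\bs{\mathbin{\natural}}

\begin{document}
\title[A Rips construction for surface bundles]{A Rips construction for surface bundles over surfaces and their BNS invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be any closed orientable surface of genus at least $2$. We show that every finitely presented group is the quotient, by a finitely generated normal subgroup, of the fundamental group of a surface bundle over $B$. A twisted form of the construction determines exactly which sets are BNS invariants of surface bundles over $B$. By an argument of Friedl and Vidussi, the characters of the base form an isolated part of the exceptional set. We prove that this is the only restriction, apart from a computability condition that holds for all finitely presented groups. In particular the BNS invariant of a surface bundle need not be polyhedral, can have infinitely many components, and need not be computable. This settles the realization side of a question of Friedl and Vidussi, and rules out an algorithmic answer to it.
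\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Bieri--Neumann--Strebel invariant $\Sigma^1(G)$ of a finitely generated group $G$ is an open subset of the sphere $S(G)$ of nonzero characters $G\to\R$ modulo positive scaling. We call a character \emph{regular} if its class lies in $\Sigma^1(G)$, and \emph{exceptional} if it lies in the complement $\Sigma^1(G)^c$. An epimorphism $\phi\colon G\to\Z$ is an \emph{algebraic fibration}, meaning that its kernel is finitely generated, precisely when $\phi$ and $-\phi$ are regular \cite{BNS87}.

Fix a closed orientable surface $B$ of genus $h\geq 2$. We write $\G=\pi_1(B)$ and $A=H_1(B;\Z)$, and let $\pi\colon\G\to A$ be the abelianization. The fundamental group of a bundle $F\hookrightarrow X\to B$ with closed orientable fiber is an extension
\begin{equation}\label{eq:ses}
1\longrightarrow K\longrightarrow G\stackrel{f}{\longrightarrow}\G\longrightarrow 1,\qquad K=\pi_1(F).
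\end{equation}
We regard $S(\G)$ as a subsphere of $S(G)$. It consists of exceptional characters.

In neighboring situations the BNS invariant is very constrained. For surface bundles over the circle it is a rational polyhedral set, by Thurston's theorem on fibered faces \cite{Th86,BNS87}. Kielak proved the same for free-by-cyclic groups \cite{Ki20}. When $X$ is K\"ahler, Delzant showed that the exceptional set is a finite union of great subspheres that come from pencils \cite{De10}; see \cite{Li26} for quasi-projective varieties.

Much less is known for a general bundle. Friedl and Vidussi \cite{FV19} proved that $G$ algebraically fibers whenever $b_1(G)>b_1(\G)$; see also \cite{KW19}, and \cite{KV22,KVW24} for later developments. Their method is to perturb a character of the base. In the form recalled in Lemma \ref{lem:nec}, it shows that $S(\G)$ is isolated from the other exceptional characters. They also found a bundle with a circle of exceptional characters that does not come from a pencil, and they asked for a complete characterization of $\Sigma^1(G)$ for surface bundles over surfaces.

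Our main result transplants the BNS invariant of a finitely presented group into a surface bundle over the given base.

\begin{thmA}
Let $A$ act on a finitely generated group $L$, and assume that $P=L\rtimes A$ is finitely presented. Then there are a surface bundle over $B$ with a section, with fiber of genus at least $2$ and group $G=K\rtimes\G$, and a $\G$--equivariant epimorphism $\rho\colon K\to L$, such that $p=(\rho,\pi)\colon G\to P$ has the following properties.
\begin{enumerate}
\item The map $p^*\colon H^1(P;\R)\to H^1(G;\R)$ is an isomorphism.
\item We have $\Sigma^1(G)^c=S(\G)\sqcup p^*\big(\Sigma^1(P)^c\big)$.
\item If $L$ is finitely presented, then $(\ker\rho)\rtimes\G$ is finitely generated.
\end{enumerate}
\end{thmA}

The case of a trivial action is an analogue, for surface bundles, of the construction of Rips \cite{Ri82}.

\begin{corB}
For every finitely presented group $Q$ there is a surface bundle over $B$ whose group $G$ maps onto $Q$ with finitely generated kernel. Moreover $H^1(G;\R)=H^1(\G;\R)\oplus H^1(Q;\R)$ and $\Sigma^1(G)^c=S(\G)\sqcup\Sigma^1(Q)^c$.
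\end{corB}

This can be combined with known examples. For instance, every rational polyhedron is the exceptional set of a finitely presented group (see \cite[Example C.3]{BGH13}), and the BNS invariant cannot be computed from a finite presentation \cite{CDKV17}. However, Corollary 2 only places exceptional characters in a subsphere complementary to $S(\G)$. Nontrivial actions remove this limitation and lead to a full classification, for which we need some terminology.

\begin{definition}
For a nonempty finite set $Y\subset\Z^n$, let $O(Y)\subset S(\Z^n)$ be the set of classes of characters that are positive on $Y$. These sets form a basis of the topology. A subset of $S(\Z^n)$ is \emph{effectively closed} if its complement is the union of a recursively enumerable family of sets $O(Y)$.

An extension (\ref{eq:ses}) \emph{realizes} a set $\E\subset S(A\oplus\Z^k)$ if there is an isomorphism $H_1(G;\Z)/\mathrm{Tor}\cong A\oplus\Z^k$ that turns $f_*$ into the projection to $A$ and $\Sigma^1(G)^c$ into $\E$.
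\end{definition}

\begin{thmC}
For $k\geq0$ and $\E\subset S(A\oplus\Z^k)$ the following are equivalent.
\begin{enumerate}
\item[(a)] The set $\E$ is realized by a surface bundle over $B$ with fiber of genus at least $2$.
\item[(b)] The set $\E$ is realized by a finitely presented extension of $\G$ by a finitely generated group.
\item[(c)] The set $\E$ is effectively closed and contains $S(\G)$ as a relatively open subset.
\end{enumerate}
\end{thmC}

Thus the BNS invariant cannot tell surface bundles from arbitrary finitely presented extensions of $\G$, and the theorem of Friedl and Vidussi is the only structural constraint. The contrast with the results of Thurston and Delzant is visible already for $k=1$.

\begin{corD}
Let $Z\subset H^1(B;\R)$ be a bounded set whose complement is a recursively enumerable union of open rational boxes. There is a surface bundle over $B$ with $H^1(G;\Z)=H^1(B;\Z)\oplus\Z c$ and
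\[ \Sigma^1(G)^c=S(\G)\cup\{[\pm(t+c)] : t\in Z\}. \]
In particular there are surface bundles over $B$ for which $\Sigma^1(G)$ is not polyhedral and has infinitely many components. There is also a single surface bundle over $B$ for which no algorithm decides whether a given class is an algebraic fibration.
\end{corD}

The proof of Theorem 1 has to overcome two difficulties. The first is to find a finite supply of mapping classes that makes the expected characters regular. For this we combine Mihailova's fiber products \cite{Mi58} with fiberwise connected sums of the kind used by Salter \cite{Sa15}.

The second is that the base is closed and prescribed. Commuting automorphisms of $L$ lift to mapping classes, but the lifts need not commute, so the surface relation fails. We show that the error can be made a product of six commutators, whatever $P$ is. The last step of this uses the displacement trick of Burago, Ivanov and Polterovich \cite{BIP08}. A cyclic cover of $B$ that depends only on $h$ has enough spare handles to absorb the error, and we then pass back from that cover to $B$.

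Theorem 3 needs in addition a supply of groups $P$. This auxiliary step involves no surfaces, and we derive it from Belyaev's embedding theorem for algebras \cite{Be78}.

\section{Proofs}

We write $[x,y]=xyx^{-1}y^{-1}$. Recall that a nonzero character $\chi$ of $G$ is regular if its \emph{half space}, the subgraph of a Cayley graph spanned by $\{\chi\geq0\}$, is connected. The same then holds for $\{\chi\geq r\}$ for every $r$. Let $G^+$ be the set of vertices in the component of $1$ in the half space. Then $G^+\cap\ker\chi$ is a subgroup, and left multiplication by it preserves $G^+$. We use the following facts from \cite{BNS87,St13}.
\begin{enumerate}
\item[(F1)] The set $\Sigma^1(G)$ is open, and $\Sigma^1(\G)=\emptyset$.
\item[(F2)] If $q\colon G\to Q$ is onto and $\chi\circ q$ is regular, then $\chi$ is regular.
\item[(F3)] A regular character is regular on every subgroup of finite index.
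\item[(F4)] A subgroup containing $[G,G]$ is finitely generated if and only if all nonzero characters vanishing on it are regular.
\end{enumerate}

We begin with two criteria for regularity. The first is a variant of known results on graphs of groups; compare \cite{CL16}.

\begin{lemma}\label{lem:adj}
Let $G_0\leq G$ be finitely generated groups, and let $\chi$ be a character of $G$ that is regular on $G_0$.
\begin{enumerate}
\item If $g\in G$ and $\chi(G_0\cap gG_0g^{-1})\neq0$, then $\chi$ is regular on $\langle G_0,g\rangle$.
\item If $G_0$ contains a normal subgroup of $G$ on which $\chi$ is nonzero, then $\chi$ is regular on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use generators of $G_0$ together with $g$. Each coset $xG_0$ meets the half space in a nonempty connected set. Choose $z\in G_0\cap gG_0g^{-1}$ with $\chi(z)>0$. For large $j$ the edge from $xz^j\in xG_0$ to $xz^jg\in xgG_0$ lies in the half space. This proves (1). For (2), adjoin generators of $G$ one at a time.
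\end{proof}

\begin{lemma}\label{lem:kill}
Let $G$ be finitely generated, let $K$ be a normal subgroup, and let $E\leq G$ be a finitely generated subgroup normalized by $K$. Let $\chi$ be a character with $\chi(E)=0$ and $\chi(K)\neq0$. If $\chi$ is regular on $G/\langle\!\langle E\rangle\!\rangle$, then it is regular on $G$.
\end{lemma}

\begin{proof}
Include among the generators of $G$ those of $E$ and some $k\in K$ with $\chi(k)>0$. Given $g\in G$, the element $g'=k^jg$ lies in $G^+$ for large $j$. As $g'\in gK$, we have $gEg^{-1}=g'Eg'^{-1}$. For $e\in E$, go from $1$ to $g'$ in the half space, then to $g'e$ inside $g'E$, and then to $g'eg'^{-1}$ along a translate of the first path, reversed. This path stays in the half space. Hence $\langle\!\langle E\rangle\!\rangle\subset G^+\cap\ker\chi$.

Now let $\chi(g)\geq0$. Lifting a path from the quotient shows that $ng\in G^+$ for some $n\in\langle\!\langle E\rangle\!\rangle$. Therefore $g\in G^+$.
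\end{proof}

Next we set up the surfaces from which the fiber will be assembled. Until the end of the proof of Theorem 1, the groups $L$ and $P$ are as in its statement.

\begin{definition}
A \emph{marked surface} $C$ is the boundary of an oriented handlebody with an open disc removed, together with a homomorphism $\rho\colon\pi_1(C)\to L$ that factors through the fundamental group of the handlebody. The base point lies on $\partial C$. We call $C$ \emph{full} if $\rho$ is onto and \emph{blank} if $\rho$ is trivial. An \emph{equivalence} is an orientation preserving homeomorphism that respects the parametrized boundaries and the markings.

We let $\M(C)$ be the group of pairs $(\phi,a)$, where $\phi$ is a mapping class of $C$ relative to $\partial C$, $a\in A$, and $\rho\circ\phi_*=a\circ\rho$. We call $\phi$ a \emph{lift} of $a$. The kernel of $\M(C)\to A$ is denoted by $\M_0(C)$.
\end{definition}

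The boundary connected sum $C\bs C'$ is again a marked surface, with group $\pi_1(C)*\pi_1(C')$. Lifts $\phi,\phi'$ of the same element of $A$ combine to a lift $(\phi,\phi')$. On a blank surface the identity is a lift of every element.

View the sum $C^{\natural M}$ of $M$ copies of $C$ as a disc with $M$ holes, with a copy of $C$ glued into each hole and joined to the base point by an arc. Since $\rho$ kills the planar part, braids of the holes define elements of $\M_0(C^{\natural M})$. Let $\sigma_i$ be the half twist that carries the $i$th summand and its arc to the next position. Then
\[ \theta=\sigma_1\sigma_2\cdots\sigma_{M-1} \]
carries the $i$th summand and its arc to the $(i+1)$st, for all $i<M$.

We use the classical fact that every automorphism of the fundamental group of a handlebody is induced by an orientation preserving homeomorphism that fixes a given disc in the boundary \cite{Gr64}.

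\begin{lemma}\label{lem:clone}
If $C$ is full and $C',C''$ have the same genus, then $C\bs C'$ is equivalent to $C\bs C''$.
\end{lemma}

\begin{proof}
Take bases $(y_i')$ and $(y_i'')$ of the handlebody groups of $C'$ and $C''$. Choose $w_i$ in the handlebody group of $C$ with $\rho(y_i''w_i)=\rho(y_i')$. The isomorphism that fixes the first free factor and sends $y_i'$ to $y_i''w_i$ respects the markings, and it is induced by a homeomorphism.
\end{proof}

The next two lemmas control the failure of lifts to commute.

\begin{lemma}\label{lem:lift}
There is a full marked surface $C$ of genus at least $2$ such that any $a,b\in A$ have lifts $\alpha,\beta\in\M(C)$ with $[\alpha,\beta]\in[\M_0(C),\M_0(C)]$.
\end{lemma}

\begin{proof}
Let $C_0$ be full of positive genus, and let $aC_0$ be the same surface with the marking $a\circ\rho$. By Lemma \ref{lem:clone}, applied once in each order, $C_0\bs C_0$ is equivalent to $C_0\bs aC_0$ and then to $aC_0\bs aC_0$. So every element of $A$ has a lift to $C_1=C_0\bs C_0$. We take $C=C_1\bs C_1\bs C_1$.

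The abelianization $V$ of $\M_0(C)$ is an $A$--module. Multiplying lifts of $a,b$ on the left by $s,s'\in\M_0(C)$ changes the class of their commutator in $V$ by $(1-b)s+(a-1)s'$. Hence the classes of commutators of lifts form a coset of a subgroup of $V$. We must show that this coset contains $0$.

Choose lifts $\alpha_1,\beta_1\in\M(C_1)$. Put $\epsilon=[\alpha_1,\beta_1]\in\M_0(C_1)$, and let $x\in V$ be the class of $(\epsilon,1,1)$. Braids conjugate $(\epsilon,1,1)$ to $(1,\epsilon,1)$ and to $(1,1,\epsilon)$. So the lifts $(\alpha_1,\alpha_1,\alpha_1)$ and $(\beta_1,\beta_1,\beta_1)$ give the class $3x$.

On the other hand, Lemma \ref{lem:clone} applied to the last two summands gives an equivalence $C\cong C_1\bs C_1\bs T$, with $T$ blank, that is the identity on the first summand. In these coordinates $(\alpha_1,\alpha_1,1)$ and $(\beta_1,\beta_1,1)$ are lifts, and they give the class $2x$. A coset containing $2x$ and $3x$ contains $0$.
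\end{proof}

We fix this surface $C$ from now on. The following is the argument of \cite{BIP08} in our setting.

\begin{lemma}\label{lem:two}
If $\epsilon$ is a product of $m$ commutators in $\M_0(C)$ and $M>m$, then $(\epsilon,1,\dots,1)$ is a product of two commutators in $\M_0(C^{\natural M})$.
\end{lemma}

\begin{proof}
Write $\epsilon=c_1\cdots c_m$ with each $c_j$ a commutator. Put $d_j=c_{j+1}\cdots c_m$ and $s=(d_0,\dots,d_{m-1},1,\dots,1)$. Then
\[ [s,\theta]=(\epsilon,c_1^{-1},\dots,c_m^{-1},1,\dots,1), \]
and $(1,c_1,\dots,c_m,1,\dots,1)$ is a single commutator.
\end{proof}

We turn to the first difficulty mentioned in the introduction. Write $K_0=\pi_1(C\bs C)$. We use that the fiber product of two epimorphisms from finitely generated groups onto a finitely presented group is finitely generated \cite{Mi58}.

\begin{lemma}\label{lem:orb}
Let $L_0$ be a finitely presented quotient of the handlebody group of $C$. Let $\rho_0\colon K_0\to L_0$ be the quotient map on both free factors, and let $R_0=\ker\rho_0$. There is a finitely generated group $\H$ of mapping classes of $C\bs C$, relative to the boundary and preserving $\rho_0$, such that:
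\begin{enumerate}
\item $R_0$ is generated by finitely many $\H$--orbits;
\item every $\H$--invariant character of $K_0$ vanishes on $R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both properties persist when $\H$ is enlarged, so we treat them separately.

(1) Cut along the boundary of the second summand and cap off the two new circles. This writes $C\bs C$ as a connected sum $S_1\# S_2$, where $S_1$ is a copy of $C$ and $S_2$ is closed. The map $\rho_0$ induces epimorphisms $\rho_i$ from $\Pi_i=\pi_1(S_i)$ to $L_0$. Let $US_i$ be the unit tangent bundle of the interior of $S_i$, and let $U_i=\pi_1(US_i)$. Choose a finite wedge of circles $\Omega$ and maps $\Omega\to US_i$ such that $\Psi=\pi_1(\Omega)$ maps onto the fiber product $U_1\times_{L_0}U_2$.

These maps define framed sections of the products $\Omega\times S_i$. The fiberwise connected sum along them is a bundle over $\Omega$ with fiber $C\bs C$, trivialized along the boundary. Let $\H$ be its monodromy group. The fundamental group of the bundle is
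\[ K_0\rtimes\Psi=G_1*_{G_{12}}G_2. \]
Here $G_i$ is the group of the complement of the section in $\Omega\times S_i$, and $G_{12}=\Z\times\Psi$. Projection to $S_i$ gives $q_i\colon G_i\to\Pi_i$, and $(q_1,q_2)$ maps $G_{12}$ onto $\Pi_1\times_{L_0}\Pi_2$. So $\rho_1q_1$ and $\rho_2q_2$ combine to a homomorphism $\psi\colon K_0\rtimes\Psi\to L_0$. It extends $\rho_0$, and it kills the section through the base point on $\partial S_1$. Hence $\H$ preserves $\rho_0$, and $\ker\psi=R_0\rtimes\Psi$. It suffices to prove that this kernel is finitely generated.

We claim that $E_i=\ker q_i$ is finitely generated. Let $Z_i$ be the space of pairs $(v,x)$, where $v\in US_i$ and $x$ is an interior point other than the foot of $v$. It fibers over $US_i$, and the complement of the section is its pullback to $\Omega$. As $US_i$ is aspherical, $G_i=\Psi\times_{U_i}\pi_1(Z_i)$. The space $Z_i$ also fibers over the interior of $S_i$, by $(v,x)\mapsto x$, with fiber the unit tangent bundle of a punctured surface. The group $U_i'$ of this fiber is finitely generated and maps onto $U_i$, as does $\Psi$. Thus $E_i=\Psi\times_{U_i}U_i'$ is finitely generated.

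Since $\psi(G_{12})=L_0$, the group $\ker\psi$ is transitive on the edges of the Bass--Serre tree. It is therefore generated by its intersections with $G_1$ and $G_2$. Given $g\in G_1\cap\ker\psi$, choose $g'\in G_{12}$ with $q_1(g')=q_1(g)$ and $q_2(g')=1$. Then $g'\in E_2$ and $gg'^{-1}\in E_1$. The same argument applies to $G_2$, so $\ker\psi=\langle E_1,E_2\rangle$.

(2) As in Lemma \ref{lem:clone}, the handlebody group of $C\bs C$ has a basis $x_1,\dots,x_g,y_1,\dots,y_g$ with $\rho_0(y_i)=1$. Choose finitely many words $r_j$ in the $x_i$ that, together with the $y_i$, normally generate the kernel of the map to $L_0$. Add to $\H$ the twists along a complete system of meridians, and homeomorphisms of the handlebody that induce the Nielsen moves $y_i\mapsto y_i^{-1}$ and $y_1\mapsto y_1r_j$. All of these preserve $\rho_0$. An invariant character vanishes on the meridians, so it factors through the handlebody group. There it vanishes on each $y_i$ and each $r_j$.
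\end{proof}

\begin{proposition}\label{prop:block}
Let $\Phi$ be a finitely generated free group with a homomorphism to $\M(C\bs C)$, whose image $A'$ in $A$ has finite index. There are $\eta_1,\dots,\eta_m\in\M_0(C\bs C)$ with the following property.

Let $\widehat\Phi$ be the free product of $\Phi$ and the free group on $y_1,\dots,y_m$, where $y_j$ acts as $\eta_j$ and maps to $0\in A'$. Let $\widehat p$ be the natural epimorphism from $\widehat G=K_0\rtimes\widehat\Phi$ to $P'=L\rtimes A'$. Let $\chi$ be a character of $\widehat G$ whose restriction to $\widehat\Phi$ factors through $A'$. Then $\chi=\chi'\circ\widehat p$ for a character $\chi'$ of $P'$. If moreover $\chi'$ is regular and $\chi(K_0)\neq0$, then $\chi$ is regular.

If $L$ is finitely presented, we can also arrange that $\ker(\rho|_{K_0})$ is generated by finitely many orbits of $\langle\eta_1,\dots,\eta_m\rangle$.
\end{proposition}

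\begin{proof}
The group $P'$ is finitely presented. So the kernel of $K_0\rtimes\Phi\to P'$ is normally generated by finitely many elements $r_i\in\ker\rho$ and $z_l\in\ker(\Phi\to A')$. The elements $k^{-1}z_l(k)$, with $k$ in a basis of $K_0$, also lie in $\ker\rho$. Choose $L_0$ as in Lemma \ref{lem:orb} so that $\rho$ factors through $\rho_0$, and so that $R_0$ contains these finitely many elements and the $r_i$. If $L$ is finitely presented, take $L_0=L$. Let the $\eta_j$ generate the group $\H$ of that lemma.

All the $y_j$ and $z_l$ preserve $\rho_0$. Hence
\[ E=R_0\rtimes\langle y_j,z_l\rangle \]
is a subgroup of $\widehat G$ normalized by $K_0$. It is finitely generated by Lemma \ref{lem:orb}(1), and its normal closure is $\ker\widehat p$. The character $\chi$ vanishes on the $y_j$ and $z_l$ by hypothesis, and on $R_0$ by Lemma \ref{lem:orb}(2). So it factors through $\widehat p$. The assertion on regularity is Lemma \ref{lem:kill}.
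\end{proof}

We can now construct the bundle.

\begin{proof}[Proof of Theorem 1]
\emph{Step 1: a cover of the base.} Write
\[ \G=\langle a_1,b_1,\dots,a_h,b_h\mid[a_1,b_1]\,w=1\rangle,\qquad w=[a_2,b_2]\cdots[a_h,b_h]. \]
Put $N=2h+10$. Let $\nu\colon\G\to\Z/N$ send $a_1$ to $1$ and the other generators to $0$, and let $\G'=\ker\nu$. Write $x^{(j)}=a_1^{-j}xa_1^j$, and put $b=b_1^{(-1)}$ and $s=a_1^{-N}$. The relation of $\G$ gives $b_1^{(j)}=w^{(j)}b_1^{(j-1)}$. By the Reidemeister--Schreier method, $\G'$ is generated by $b$, $s$ and the $a_i^{(j)},b_i^{(j)}$ with $i\geq2$ and $0\leq j<N$, subject to
\[ w^{(N-1)}\cdots w^{(1)}w^{(0)}\,[b,s]=1. \]

The $a_i^{(j)},b_i^{(j)}$ with $j\geq2$ form a standard basis for a surface with one boundary component, of genus $r=(N-2)(h-1)\geq2h+8$. On this surface $\pi$ is given by $2h$ integral cohomology classes. The mapping class group surjects onto $\mathrm{Sp}(2r,\Z)$, which is transitive on primitive vectors \cite{FM12}. Treating the classes one at a time, we can concentrate them on the last $2h$ handles. This gives a new basis $u_1,v_1,\dots,u_r,v_r$ in which the relation reads
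\begin{equation}\label{eq:rel}
[u_1,v_1]\cdots[u_r,v_r]\;w^{(1)}w^{(0)}\,[b,s]=1,
\end{equation}
and $\pi(u_l)=\pi(v_l)=0$ for $l\leq8$. We call these eight pairs \emph{spare}, and the other pairs of generators in (\ref{eq:rel}) \emph{ordinary}.

Let $\G_0\leq\G'$ be generated by $b$, $s$ and all the $u_l,v_l$. Its image $A'=\pi(\G_0)$ has finite index in $A$. It contains $\pi(a_2)$, and together with $\pi(a_1)$ it generates $A$.

\emph{Step 2: a monodromy over the cover.} For each ordinary pair $(x,y)$, choose lifts $\tilde x,\tilde y\in\M(C)$ of $\pi(x),\pi(y)$ as in Lemma \ref{lem:lift}. For $0\leq j<N$ choose a lift $\lambda_j\in\M(C)$ of $\pi(a_1^j)$, with $\lambda_0=1$. We may assume that
\begin{equation}\label{eq:match}
\tilde a_2^{(1)}=\lambda_1^{-1}\tilde a_2^{(0)}\lambda_1,\qquad \tilde b_2^{(1)}=\lambda_1^{-1}\tilde b_2^{(0)}\lambda_1.
\end{equation}
Let $\epsilon$ be the product of the commutators $[\tilde x,\tilde y]$, in the order in which the ordinary pairs occur in (\ref{eq:rel}). It lies in $[\M_0(C),\M_0(C)]$.

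Let $\Phi$ be the free group on the ordinary generators of $\G_0$, where $x$ acts on $C\bs C$ as $(\tilde x,\tilde x)$. Proposition \ref{prop:block} provides $\eta_1,\dots,\eta_m$ and $\widehat G$. Choose $M$ larger than $2m+2$ and than the commutator length of $\epsilon$, and put $W=C^{\natural M}$.

Lemma \ref{lem:clone}, applied to the last $M-2$ summands, gives an equivalence $W\cong C\bs C\bs C\bs T$, with $T$ blank, that is the identity on the first two summands. For $\alpha\in\M(C)$, let $\alpha^W\in\M(W)$ be $(\alpha,\alpha,\alpha,1)$ in these coordinates. The map $\alpha\mapsto\alpha^W$ is a homomorphism over $A$. The element $\epsilon^W$ is a product of three conjugates of $(\epsilon,1,\dots,1)$ in $\M_0(W)$. By Lemma \ref{lem:two} it is a product of six commutators there, and so is its inverse.

Define $\mu'\colon\G'\to\M(W)$ as follows.
\begin{itemize}
\item An ordinary generator $x$ goes to $\tilde x^W$.
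\item The pair $(u_1,v_1)$ goes to $(\theta,1)$.
\item The pair $(u_2,v_2)$ goes to $(\eta,1)$. Here $\eta$ acts as $\eta_j$ on the summands $2j-1$ and $2j$, for $1\leq j\leq m$, and as the identity elsewhere.
\item The other six spare pairs go to pairs in $\M_0(W)$ whose commutators have product $(\epsilon^W)^{-1}$.
\end{itemize}
Then (\ref{eq:rel}) is satisfied, and $\mu'(\gamma)$ is a lift of $\pi(\gamma)$ for every $\gamma\in\G'$.

\emph{Step 3: a monodromy over $B$.} Take a sphere with $N$ holes arranged symmetrically around the equator, and glue copies $W_0,\dots,W_{N-1}$ of $W$ into the holes. This is the fiber $F$. Its base point is the north pole, joined to each $W_j$ by an arc so that the rotation of order $N$ permutes the arcs. The markings of the $W_j$ define an epimorphism $\rho\colon K=\pi_1(F)\to L$. Let $C_{j,i}$ be the $i$th summand of $W_j$, and let $K_{j,i}\leq K$ be its fundamental group. We identify $K_0$ with $\langle K_{0,1},K_{0,2}\rangle$.

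For $\gamma\in\G$, let $\mu(\gamma)$ rotate the planar part by $\nu(\gamma)$ steps and map $W_j$ to $W_{j'}$ by
\[ \lambda_{j'}^W\;\mu'(a_1^{-j'}\gamma a_1^{j})\;(\lambda_j^W)^{-1}. \]
Here $0\leq j,j'<N$ and $j'\equiv j+\nu(\gamma)$ modulo $N$. This defines a homomorphism $\mu$ from $\G$ to the based mapping class group of $F$, and $\rho\circ\mu(\gamma)_*=\pi(\gamma)\circ\rho$.

This monodromy only permutes the $W_j$, so we modify it to mix them. Let $W_j'$ be the sum of the last $M-2$ summands of $W_j$. View $W_0\bs W_1\subset F$ as the sum of the six pieces
\[ C_{0,1},\ C_{0,2},\ W_0',\ C_{1,1},\ C_{1,2},\ W_1'. \]
Let $\sigma=\sigma_2^{-1}\sigma_3^{-1}\sigma_4\sigma_3\sigma_2$, as a braid of these pieces. It interchanges $C_{0,2}$ and $C_{1,2}$, is the identity on the other pieces, and preserves $\rho$. On $K$ it maps $K_{0,2}$ onto $K_{1,2}$, and it fixes pointwise $K_{0,1}$ and each $\pi_1(W_j)$ with $j\geq2$.

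By (\ref{eq:match}), the class $\mu(b_2)$ acts on both $W_0$ and $W_1$ as $(\tilde b_2^{(0)})^W$. So it preserves the six pieces, is the identity on the planar part around them, and acts in the same way on $C_{0,2}$ and $C_{1,2}$. It therefore commutes with $\sigma$, and $[\mu(a_2)\sigma,\mu(b_2)]=[\mu(a_2),\mu(b_2)]$. Replacing $\mu(a_2)$ by $\mu(a_2)\sigma$, and keeping the images of the other generators, gives a new homomorphism.

Let $X\to B$ be the bundle with section that has this new monodromy, and let $G=K\rtimes\G$ be its group. Then $p=(\rho,\pi)\colon G\to P$ is an epimorphism. Conjugation in $G$ has the following properties.
\begin{enumerate}
\item[(i)] The group $\G_0$ acts on $\pi_1(W_0)$ through $\mu'$. In particular $u_1$ preserves $\rho$ and maps $K_{0,i}$ onto $K_{0,i+1}$ for $i<M$.
\item[(ii)] The element $a_2$ preserves $K_{0,1}$ and maps $K_{0,2}$ onto $K_{1,2}$.
\item[(iii)] The element $a_1$ maps $\pi_1(W_j)$ onto $\pi_1(W_{j+1})$, with indices modulo $N$, and it maps $K_{0,2}$ onto $K_{1,2}$.
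\end{enumerate}
Only (i) needs comment. It holds for $\mu$ by definition. The group $\G_0$ is generated by $b$, $s$ and the $a_i^{(j)},b_i^{(j)}$ with $2\leq j<N$. Of these only the $a_2^{(j)}$ are affected by the modification. But $a_1^j$ carries $\pi_1(W_0)$ to $\pi_1(W_j)$, which $\sigma$ fixes.

By (i), the element $u_1^{2-2j}u_2u_1^{2j-2}$ acts on $K_0$ as $\eta_j$. We obtain a homomorphism $\iota\colon\widehat G\to G$ that sends $y_j$ to this element and is the obvious map on $K_0$ and on $\Phi$. It satisfies $p\circ\iota=\widehat p$. Every character $\chi$ of $G$ factors on $\G$ through $\pi$, so Proposition \ref{prop:block} applies to $\chi\circ\iota$.

\emph{Step 4: the characters of $G$.} Let $\chi$ be a character of $G$. By Proposition \ref{prop:block} there is an $A'$--invariant character $c$ of $L$ with $\chi=c\circ\rho$ on $K_0$. By (i) the same equality holds on $\pi_1(W_0)$. By (iii),
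\[ \chi=c\circ\pi(a_1)^{-j}\circ\rho\quad\text{on }\pi_1(W_j). \]
By (ii), and since $\pi(a_2)\in A'$, we also have $\chi=c\circ\rho$ on $K_{1,2}$. As $\rho(K_{1,2})=L$, comparing the two formulas shows that $c$ is invariant under $\pi(a_1)$, hence under $A$. Thus $\chi=c\circ\rho$ on all of $K$, and $\chi$ factors through $p$. This proves (1).

The characters in $S(\G)$ and in $p^*(\Sigma^1(P)^c)$ are exceptional by (F1) and (F2). These two sets are disjoint by (F4), because $L$ is finitely generated.

Conversely, let $\chi=\bar\chi\circ p$ with $\bar\chi$ regular and $\chi(K)\neq0$. Then $\chi$ is nonzero on every $K_{j,i}$, and $\bar\chi$ is regular on $P'$ by (F3). By Proposition \ref{prop:block} and (F2), the character $\chi$ is regular on $\iota(\widehat G)$, which contains $K_0$. We now enlarge this subgroup three times, using Lemma \ref{lem:adj}(1).
\begin{itemize}
\item Adjoin $u_1$. The relevant intersection contains $K_{0,2}$, and the new group contains $\pi_1(W_0)$.
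\item Adjoin $a_2$. The intersection contains $K_{0,1}$, and the new group contains $K_{1,2}$.
\item Adjoin $a_1$. The intersection contains $K_{1,2}$, and the new group contains $K$.
\end{itemize}
By Lemma \ref{lem:adj}(2), $\chi$ is regular on $G$. This proves (2).

\emph{Step 5: the kernel of $\rho$.} Assume that $L$ is finitely presented. Let $R=\ker\rho\leq K$, and let $R'$ be generated by the $\G$--conjugates of $R\cap K_0$. By the last part of Proposition \ref{prop:block}, the group $R'$ is generated by finitely many $\G$--orbits. So (3) will follow from $R=R'$.

Call two $\G$--conjugates $K',K''$ of $K_0$ \emph{adjacent} if $\rho(K'\cap K'')=L$. In that case $R'K'=R'K''$, because $R\cap K'$ and $R\cap K''$ lie in $R'$. Let $\mathcal C$ be the connected component of $K_0$ for this relation. The conjugates of $K_0$ by $u_1$ and by $a_2$ are adjacent to $K_0$, and its conjugates by $a_1$ and by $a_2$ are adjacent to each other. So $\mathcal C$ is invariant under $u_1$ and $a_1$, and its members generate $K$.

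The set $R'K_0$ equals $R'K'$ for every $K'\in\mathcal C$. It is thus invariant under right multiplication by each such $K'$, and so $R'K_0=K$. It follows that $R=R'(R\cap K_0)=R'$.
\end{proof}

\begin{proof}[Proof of Corollary 2]
Apply Theorem 1 to $L=Q$ with the trivial action, so that $P=Q\times A$. The kernel of $G\to Q$ is $(\ker\rho)\rtimes\G$. By the formula for direct products \cite{St13} we have $\Sigma^1(Q\times A)^c=\Sigma^1(Q)^c$.
\end{proof}

We pass to Theorem 3 and start with the necessary conditions. The second of them is the perturbation argument of \cite{FV19,KW19}.

\begin{lemma}\label{lem:nec}
Let $G$ be a finitely presented extension as in (\ref{eq:ses}), where $K$ is any finitely generated group. Then $\Sigma^1(G)^c$ is effectively closed and contains $S(\G)$ as a relatively open subset.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set. By the $\Sigma^1$--criterion \cite[Theorem A3.1]{St13}, $\chi$ is regular if and only if the following data exist: a generator $t$ with $\chi(t)>0$ and, for each generator $y$, a path from $t$ to $yt$ along which $\chi>\min(0,\chi(y))$. The possible data can be enumerated. For fixed data the inequalities define a computable finite union of sets $O(Y)$. This proves the first assertion.

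The characters of $\G$ are exceptional by (F1) and (F2). Let $\chi_0$ be one of them, and choose $g\in G$ with $\chi_0(g)\neq0$. By (F4), $\chi_0$ is regular on $\langle K,g\rangle$, and by (F1) so is every nearby character $\chi$. If $\chi(K)\neq0$, then $\chi$ is regular on $G$ by Lemma \ref{lem:adj}(2).
\end{proof}

It remains to supply groups $P$ for Theorem 1. The next lemma is a simple case of the commutator calculus used to present Steinberg groups; compare \cite{KM99}.

\begin{lemma}\label{lem:aff}
Let $\Lambda$ be a finitely presented unital $\F_2$--algebra that is generated by finitely many involutions. There is a group $H$, generated by involutions and acting on the row vectors $\Lambda^2$ by right multiplication by matrices, such that $\Lambda^2\rtimes H$ is finitely presented. For each $\lambda\in\Lambda$, the $H$--module $\lambda\Lambda^2$ is generated by $(\lambda,0)$.
\end{lemma}

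\begin{proof}
Write $\Lambda=\F_2[\Theta]/I$, where $\Theta$ is a free product of finitely many groups of order $2$ and $I$ is a finitely generated ideal. Obtain $H_0$ from $\Theta\times\Theta$ by adjoining involutions $u,v$ that commute with the diagonal. It acts on $\F_2[\Theta]^2$, with $\Theta\times\Theta$ acting by diagonal matrices and
\[ (r,r')u=(r,r+r'),\qquad (r,r')v=(r+r',r'). \]

Adjoin to $H_0$ two commuting involutions $x,y$, where $x$ commutes with $1\times\Theta$, $y$ commutes with $\Theta\times1$, and
\[ x^u=xy,\qquad y^u=y,\qquad x^v=x,\qquad y^v=xy. \]
Put $x_g=x^{(g,1)}$ and $y_g=y^{(1,g)}$. Conjugating by $(g,g')$ gives $[x_g,y_{g'}]=1$. Conjugating by $(g,g)$ shows that the displayed relations hold for $x_g,y_g$. Applying $v$ and $u$ to $[x_g,y_{g'}]=1$ then gives $[x_g,x_{g'}]=[y_g,y_{g'}]=1$. So our finitely presented group is $\F_2[\Theta]^2\rtimes H_0$.

For a generator $z=g_1+\dots+g_l$ of $I$, let $u_z$ be the product of the elements $u^{(1,g_i)}$. It acts by $(r,r')\mapsto(r,r'+rz)$. Let $H$ be the quotient of $H_0$ by these finitely many elements. Killing them in the semidirect product also kills the submodule generated by all $(0,rz)$, which is $I\oplus I$. The result is $\Lambda^2\rtimes H$. The last assertion follows by using the diagonal matrices and $u$.
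\end{proof}

We also need Belyaev's theorem \cite{Be78}: a finitely generated associative $\F_2$--algebra with a recursively enumerable set of defining relations embeds in a finitely presented one. We do not assume that the embedding preserves the identity.

\begin{proposition}\label{prop:supply}
Let $\E\subset S(\Z^n)$ be effectively closed. There is a finitely presented group $P=J\rtimes\Z^n$, with $J$ generated by involutions, such that $\Sigma^1(P)^c=\E$.
\end{proposition}

\begin{proof}
Let the complement of $\E$ be the recursively enumerable union of the sets $O(Y_j)$. Let $\mathcal P_j$ be the finite set of shortest lattice paths from $0$ to a point of $Y_j$. Let $\Lambda_0$ be the unital $\F_2$--algebra generated by commuting units $t_1,\dots,t_n$ and an idempotent $e$, subject to the following relations. The idempotents $e_a=t^aet^{-a}$, for $a\in\Z^n$, commute, and
\begin{equation}\label{eq:horn}
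e_0\prod_{\gamma\in\mathcal P_j}(1-e_\gamma)=0\quad\text{for all }j,
\end{equation}
where $e_\gamma$ is the product of the $e_a$ over the vertices $a$ of $\gamma$.

Let $[\xi]\in\E$. On the vector space with basis $(\delta_b)_{b\in\Z^n}$, let $t^a\delta_b=\delta_{a+b}$. Let $e$ fix $\delta_b$ if $\xi(b)\geq0$ and kill it otherwise. Each $Y_j$ contains a point $a$ with $\xi(a)\leq0$. Taking the descending steps first gives a path in $\mathcal P_j$ from $0$ to $a$ on which $\xi\leq0$. So (\ref{eq:horn}) holds, and we have a $\Lambda_0$--module. Evaluating on $\delta_0$ gives
\begin{equation}\label{eq:nonzero}
e_0\prod_{a\in Y}(1-e_a)\neq0\quad\text{whenever $Y$ is finite and $\xi>0$ on $Y$.}
\end{equation}

Embed $\Lambda_0$ in a finitely presented algebra, adjoin an identity, and pass to $2\times2$ matrices. The resulting algebra $\Lambda$ is finitely presented. It is generated by finitely many elementary matrices, which are involutions. If $1_0\in\Lambda$ is the image of the identity of $\Lambda_0$, replace $t_i$ by the unit $t_i+1-1_0$. The $e_a$ are unchanged, and (\ref{eq:horn}) and (\ref{eq:nonzero}) hold in $\Lambda$.

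Take $H$ from Lemma \ref{lem:aff}, and put $V_a=e_a\Lambda^2=t^aV_0$. The group $D=V_0\rtimes H$ is finitely presented, being the quotient of $\Lambda^2\rtimes H$ by the cyclic module $(1-e)\Lambda^2$. Define $P$ by adjoining to $D$ a copy $\{z^a\}$ of $\Z^n$ that commutes with $H$, with the relations
\[ z^vxz^{-v}=t^vx\qquad\text{for }x\in V_0\cap V_{-v}, \]
where $v$ runs over the standard basis of $\Z^n$. The module $V_0\cap V_{-v}=e_0e_{-v}\Lambda^2$ is cyclic, so $P$ is finitely presented. We have $P=J\rtimes\Z^n$, where $J$ is generated by the groups $D_a=z^aDz^{-a}$, and hence by involutions. There is a homomorphism $P\to\Lambda^2\rtimes(H\times\Z^n)$ that maps $D_a$ onto $V_a\rtimes H$.

Let $[\chi]\in O(Y_j)$. Map $V_a$ to $D_a$ by $x\mapsto z^a(t^{-a}x)z^{-a}$. For neighbors $a,a'$ in the lattice, the relations say that these maps agree on $V_a\cap V_{a'}$. So if $\gamma\in\mathcal P_j$ ends at $a$, the subgroup $e_\gamma\Lambda^2$ of $D_0$ lies in $D_a$. By (\ref{eq:horn}) these subgroups generate $V_0$. Hence $D_0\leq\langle D_a:a\in Y_j\rangle$. Iterating, we see that $J$ is generated by the $D_a$ with $\chi(a)\geq0$. Each of these lies in $P^+\cap\ker\chi$, so $J$ does too. As $P/J$ is abelian, $\chi$ is regular.

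Now let $[\xi]\in\E$, and suppose that $\xi$ is regular. Reading paths in the half space shows that $J$ is generated by the $D_a$ with $\xi(a)\geq0$. After a conjugation, the $D_a$ with $\xi(a)>0$ suffice. Mapping to $\Lambda^2\rtimes H$, we find $e_0\in\sum_{a\in Y}e_a\Lambda$ for a finite set $Y$ on which $\xi>0$. Left multiplication by $\prod_{a\in Y}(1-e_a)$ contradicts (\ref{eq:nonzero}).
\end{proof}

\begin{proof}[Proof of Theorem 3]
Clearly (a) implies (b), and (b) implies (c) by Lemma \ref{lem:nec}.

Assume (c), and put $\E'=\E\setminus S(\G)$. By compactness, finitely many sets $O(Y)$ cover $S(\G)$ and miss $\E'$. So $\E'$ is effectively closed. Proposition \ref{prop:supply} gives a finitely presented group $P=J\rtimes(A\oplus\Z^k)$ with $H_1(P;\Z)/\mathrm{Tor}=A\oplus\Z^k$ and $\Sigma^1(P)^c=\E'$. Write $P=L\rtimes A$, where $L=J\rtimes\Z^k$. The characters that vanish on $L$ form $S(\G)$, which misses $\E'$. By (F4), $L$ is finitely generated.

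Apply Theorem 1. The map $p$ is onto and induces an isomorphism on $H^1(\,\cdot\,;\R)$, so it induces an isomorphism on $H_1/\mathrm{Tor}$. The exceptional set of the bundle is $S(\G)\sqcup\E'=\E$.
\end{proof}

\begin{proof}[Proof of Corollary 4]
The set in the statement satisfies condition (c) of Theorem 3 with $k=1$. For the first example, let $Z$ consist of $0$ and the round spheres of radius $1/j$ about $0$, for all $j\geq1$.

For the second, choose a primitive class $t_0\in H^1(B;\Z)$ and a set $\mathcal K$ of positive integers that is recursively enumerable but not recursive. Let $Z=\{0\}\cup\{t_0/j:j\geq1,\ j\notin\mathcal K\}$. For $j\geq1$, the primitive class $t_0+jc$ is an algebraic fibration if and only if $j\in\mathcal K$.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item In the last example, the primitive classes that are not algebraic fibrations do not form a recursively enumerable set. So no computable family of obstructions detects all of them. For $3$--manifolds, twisted Alexander polynomials do \cite{FV11}.
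\item The genus of our fiber depends on $P$. We do not determine which exceptional sets occur when the genera of both base and fiber are fixed.
\item The proof of Theorem 1 uses that $\G$ acts on $L$ through its abelianization, both in Lemma \ref{lem:lift} and to find the spare handles. We do not know whether every extension of $\G$ by a finitely generated group is a quotient, over $\G$, of the group of a surface bundle over $B$.
\end{enumerate}
\end{remarks}

\begin{thebibliography}{CDKV17}
\bibitem[Be78]{Be78} V. Ya. Belyaev, \emph{Subrings of finitely presented associative rings}, Algebra i Logika 17 (1978), 627--638.
\bibitem[BGH13]{BGH13} M. G. Benli, R. Grigorchuk, P. de la Harpe, \emph{Amenable groups without finitely presented amenable covers}, Bull. Math. Sci. 3 (2013); arXiv:1206.2072.
\bibitem[BNS87]{BNS87} R. Bieri, W. D. Neumann, R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.
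\bibitem[BIP08]{BIP08} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250.
\bibitem[CL16]{CL16} C. Cashen, G. Levitt, \emph{Mapping tori of free group automorphisms, and the Bieri--Neumann--Strebel invariant of graphs of groups}, J. Group Theory 19 (2016), 191--216.
\bibitem[CDKV17]{CDKV17} B. Cavallo, J. Delgado, D. Kahrobaei, E. Ventura, \emph{Algorithmic recognition of infinite cyclic extensions}, J. Pure Appl. Algebra 221 (2017), 2157--2179.
\bibitem[De10]{De10} T. Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010), 119--125.
\bibitem[FM12]{FM12} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[FV11]{FV11} S. Friedl, S. Vidussi, \emph{Twisted Alexander polynomials detect fibered $3$--manifolds}, Ann. of Math. 173 (2011), 1587--1643.
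\bibitem[FV19]{FV19} S. Friedl, S. Vidussi, \emph{BNS invariants and algebraic fibrations of group extensions}, arXiv:1912.10524.
\bibitem[Gr64]{Gr64} H. B. Griffiths, \emph{Automorphisms of a $3$--dimensional handlebody}, Abh. Math. Sem. Univ. Hamburg 26 (1964), 191--210.
\bibitem[Ki20]{Ki20} D. Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. 219 (2020), 1009--1068.
\bibitem[KV22]{KV22} D. H. Kochloukova, S. Vidussi, \emph{Higher dimensional algebraic fiberings of group extensions}, arXiv:2205.05246.
\bibitem[KVW24]{KVW24} R. Kropholler, S. Vidussi, G. Walsh, \emph{Virtual algebraic fibrations of surface-by-surface groups and orbits of the mapping class group}, J. Algebra 651 (2024), 1--18.
\bibitem[KW19]{KW19} R. Kropholler, G. Walsh, \emph{Incoherence and fibering of many free-by-free groups}, arXiv:1910.09601.
\bibitem[KM99]{KM99} S. Krsti\'c, J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999), 175--183.
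\bibitem[Li26]{Li26} Y. Liu, \emph{A Lefschetz alternative for real characters on smooth quasi-projective varieties}, arXiv:2611.11195.
\bibitem[Mi58]{Mi58} K. A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.
\bibitem[Ri82]{Ri82} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982), 45--47.
\bibitem[Sa15]{Sa15} N. Salter, \emph{Surface bundles over surfaces with arbitrarily many fiberings}, Geom. Topol. 19 (2015), 2901--2923.
\bibitem[St13]{St13} R. Strebel, \emph{Notes on the Sigma invariants}, arXiv:1204.0214.
\bibitem[Th86]{Th86} W. P. Thurston, \emph{A norm for the homology of $3$--manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.
\end{thebibliography}

\end{document}
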